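\documentclass[11pt,leqno]{article}
\usepackage{amsmath,amsthm,amssymb,enumerate}
\usepackage[colorlinks=true]{hyperref}
\numberwithin{equation}{section}
\def\R{\mathbb R}
\def\Z{\mathbb Z}
\def\cU{\mathcal U}
\def\cK{\mathcal K}
\def\cR{\mathcal R}
\def\cS{\mathcal S}
\def\id{\mathrm{id}}
\def\Diff{\mathrm{Diff}}
\def\hE{\widehat E}
\def\hP{\widehat\Pi}
\def\hB{\widehat B}
\def\hR{\widehat R}
\newtheorem{theo}{Theorem}
\newtheorem{coro}[theo]{Corollary}
\newtheorem{lemma}{Lemma}[section]
\newtheorem{definition}[lemma]{Definition}
\theoremstyle{remark}
\newtheorem{remark}[lemma]{Remark}

\begin{document}
\title{Robustly infinitely many sinks near dissipative\\ homoclinic tangencies, below class $C^2$}
\author{Claude}
\date{Autonomous unpublished manuscript}
\maketitle

\begin{abstract}
We prove that every smooth diffeomorphism with a sectionally dissipative homoclinic tangency is accumulated, for each $1<r<2$, by a $C^r$-open set of diffeomorphisms which all have infinitely many sinks. In the $C^1$ and little H\"older spaces, we prove that finiteness of the number of sinks is not prevalent in any neighborhood of such a map. The results hold in every dimension at least two. They apply to area-contracting surface maps such as the H\'enon maps.
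\end{abstract}

\tableofcontents

\section{Introduction}
How many attractors a typical dynamical system has is a basic question of bifurcation theory. Newhouse \cite{Ne74,Ne79} found that, near a dissipative homoclinic tangency of a surface diffeomorphism, there are open sets in which a Baire generic map has infinitely many sinks. This \emph{Newhouse phenomenon} was extended to sectionally dissipative tangencies in any dimension in \cite{PV}, and it also occurs in class $C^{1+\alpha}$, see \cite{Cr}. The sinks of these constructions survive in very thin windows of parameters, and so the phenomenon was expected to be negligible \cite{TLY}. Palis \cite{Pa} conjectured that systems with finitely many attractors are dense, and typical in a probabilistic sense. In a Banach space, the standard notion of probabilistic typicality is the prevalence of Hunt, Sauer and Yorke \cite{HSY}, which goes back to Christensen \cite{Ch}.

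Gorodetski and Kaloshin \cite{GK} proved that, near a dissipative tangency, a prevalent surface diffeomorphism has finitely many sinks which pass a bounded number of times near the tangency. In the opposite direction, Berger \cite{Be16,Be17} built open sets of finitely smooth families in which a generic family has infinitely many sinks at every parameter. These examples are surface endomorphisms, or diffeomorphisms in dimension at least three; see also \cite{BCP}. In sectionally dissipative Newhouse domains, Mints and Turaev \cite{MT} recently obtained a dense set of families with infinitely many sinks on an open set of parameters. None of these works decides whether the Newhouse phenomenon is negligible in the sense of prevalence. The question is recorded as open in \cite{BCP}, and it is one of the stated motivations of the parametric linearization theorem of Berger and Reinke \cite{BR}. We answer it near every sectionally dissipative tangency, in every regularity $1\le r<2$: the phenomenon is not negligible. In the H\"older topologies it even holds on open sets, so that the density conjecture fails there. We do not settle the case $r\ge2$.

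\section{Main results}
\subsection{Statement of the main theorems}
Let $M$ be a closed manifold of dimension $d\ge2$. We embed it smoothly in some $\R^N$, and denote by $\pi$ a smooth retraction of a tubular neighborhood onto $M$. Given a $C^1$-diffeomorphism $f$ of $M$ and a $C^1$-small map $v\colon M\to\R^N$, we put
\[ f_v:=\pi\circ(f+v). \]
For $0<\alpha<1$, let $C^{1+\alpha}$ be the usual H\"older space with its norm topology. Let $c^{1+\alpha}$ be the \emph{little H\"older space}, that is, the closure of the smooth maps in $C^{1+\alpha}$. By a \emph{sink} we mean a hyperbolic attracting periodic orbit.

We consider a $C^\infty$-diffeomorphism $g$ of $M$ with a periodic point $O$ such that:
\begin{enumerate}[$(H_1)$]
\item $O$ is a \emph{sectionally dissipative} saddle: it has a simple multiplier $\mu$ with $|\mu|>1$, and $|\lambda\mu|<1$ for every other multiplier $\lambda$.
\item The stable and unstable manifolds of the orbit of $O$ have a point of non-transverse intersection.
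\end{enumerate}

\begin{theo}\label{thm:open}
If $g$ satisfies $(H_1)$ and $(H_2)$, then for every $0<\alpha<1$ it belongs to the closure of an open subset of $\Diff^{1+\alpha}(M)$ in which every diffeomorphism has infinitely many sinks.
\end{theo}

These open sets are centered at maps which are not $C^{1+\alpha}$-limits of smooth maps. In the spaces where smooth maps are dense, we prove the following counterpart.

\begin{theo}\label{thm:compact}
Let $X$ be $C^1(M,\R^N)$, or $c^{1+\alpha}(M,\R^N)$ with $0<\alpha<1$. Let $g$ satisfy $(H_1)$ and $(H_2)$, and let $\cU$ be a neighborhood of $g$ among the diffeomorphisms of $M$ which belong to $X$. Then there is $\varepsilon>0$ with the following property. For every compact subset $\cK$ of the $\varepsilon$-ball of $X$, there is $f\in\cU$ such that, for \emph{every} $v\in\cK$, the map $f_v$ belongs to $\cU$ and has infinitely many sinks.
\end{theo}

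Both theorems are proved by renormalization. We add to $g$ a small function $\Phi$ with structure at all scales, and show that the return map has infinitely many nested renormalizations, each with a sink. The first return to a small interval magnifies a perturbation of the map, so the issue is to keep the perturbation small at every level. In the H\"older case, its value is cancelled by letting the orbit pass five times through the same small region, with weights of alternating signs. Its slope is compensated by choosing one among many candidate intervals. What remains has exactly the scaling of the H\"older norm, and does not grow.

The idea of making sinks insensitive to perturbations is inspired by the paratangencies of \cite{Be16}, though the mechanism is different. The rescaling near a tangency is classical \cite{TLY,PT,PV}, and we write return maps in implicit form as in \cite{PY}.

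\subsection{Applications}
Following \cite{Ch,HSY}, a subset $\cS$ of a Banach space $X$ is \emph{shy} if it lies in a Borel set $\cS'$ for which some compactly supported Borel probability measure $m$ satisfies $m(\cS'+v)=0$ for all $v\in X$. The complement of a shy set is \emph{prevalent}.

\begin{coro}\label{cor:shy}
Let $X$ be one of the spaces $C^1$, $c^{1+\alpha}$, $C^{1+\alpha}$ of maps $M\to\R^N$, with $0<\alpha<1$. Let $g$ and $\cU$ be as above. Then the set $\cS$ of maps $F\in X$ such that $\pi\circ F$ belongs to $\cU$ and has infinitely many sinks is not shy. Hence finiteness of the number of sinks is not prevalent in any neighborhood of $g$.
\end{coro}
\begin{proof}
We use the standard criterion by translates of compact sets, see \cite{EN}. Let $m$ be a compactly supported probability measure. For every $\varepsilon>0$ there are $v_0\in X$ and a compact subset $\cK$ of the $\varepsilon$-ball with $m(v_0+\cK)>0$. If $\varepsilon$ is small, Theorem~\ref{thm:open} or Theorem~\ref{thm:compact} gives $f$ with $f+\cK\subset\cS$. So $\cS-f+v_0$ contains $v_0+\cK$, which has positive measure.
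\end{proof}

\begin{remark}
The proofs only involve a neighborhood of the closure of one homoclinic orbit, so compactness of $M$ plays no role. For instance, let $g(x,y)=(a-x^2-by,x)$, with $0<|b|<1$, be a H\'enon map with a homoclinic tangency. Then $(H_1)$ is automatic. We obtain $C^{1+\alpha}$-open sets of uniformly area-contracting maps, arbitrarily close to $g$, which all have infinitely many sinks.
\end{remark}

\begin{remark}
Our sinks pass $5^n$ or $4^n$ times near the tangency, with $n\to\infty$. They are thus of the kind left aside in \cite{GK}.
\end{remark}

\section{Proof of the main theorems}
We use the maximum norm on each $\R^m$, and put $I=[-1,1]$. A \emph{box} is a product of compact intervals of positive length. We write $\|h\|_0$ for the uniform norm and $[h]_\alpha$ for the H\"older seminorm. For $0<\alpha<1$ we put $\|h\|_\alpha=\|h\|_0+[h]_\alpha$. For $0\le\alpha<1$ we put $\|h\|_{1+\alpha}=\|h\|_0+\|Dh\|_\alpha$, so that $\alpha=0$ is the $C^1$ case.

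A family of maps is \emph{$\alpha$-little} if their derivatives have a common modulus of continuity which is $o(h^\alpha)$ as $h\to0$. Compact subsets of $c^{1+\alpha}$ are $\alpha$-little, and compact subsets of $C^1$ are $0$-little. For families which are bounded in $C^1$, this property is preserved by composition, by the chain rule, and by solving the implicit equations of Lemma~\ref{lem:implicit}.

The return maps that we study are interval maps with a weak memory of the past.

\begin{definition}
A \emph{system} is a pair of $C^1$-maps $E\colon I\times I\times B\to\R$ and $\Pi\colon I\times B\to B$, where $B\subset\R^d$ is a box of diameter at most $2$ and $\|\partial_2E\|_0<1$. A \emph{profile} is a $C^1$-function $\Phi$ with compact support in $(-1,1)$. Together they define a map $R_\Phi\colon(x,p)\mapsto(x',p')$ by
\begin{equation}\label{eq:system}
\Phi(x)=x'+E(x,x',p),\qquad p'=\Pi(x,p).
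\end{equation}
Its domain is the set of $(x,p)$ with $x\in(-1,1)$ for which the first equation has a solution $x'\in(-1,1)$.
\end{definition}

Here $\partial_1,\partial_2,\partial_3$ are the derivatives in $x,x',p$. The map $R_\Phi$ is $C^1$ on a relatively open subset of $I\times B$. A periodic orbit of $R_\Phi$ is a sink if the derivative over the period has spectral radius less than $1$. For $\delta>0$, let $\Sigma_\alpha(\delta)$ be the set of systems such that
\[ \|E\|_{1+\alpha}\le\delta/2\quad\text{and}\quad\|D\Pi\|_\alpha\le\delta. \]
The theorems follow from three lemmas.

\begin{lemma}\label{lem:reduction}
Let $g$ satisfy $(H_1)$ and $(H_2)$. Let $0\le\alpha<1$, let $\delta,A>0$, and let $\cU$ be a $C^{1+\alpha}$-neighborhood of $g$. There are $\varepsilon>0$, a system $(E_v,\Pi_v)\in\Sigma_\alpha(\delta)$ for each $v$ with $\|v\|_{1+\alpha}<\varepsilon$, and a diffeomorphism $f=f^\Phi$ for each profile with $\|\Phi\|_{1+\alpha}\le A$, such that:
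\begin{enumerate}[(a)]
\item $f_v\in\cU$, and $f$ is little H\"older if $\Phi$ is;
\item if $v$ ranges in an $\alpha$-little family, then so does $(E_v,\Pi_v)$;
\item if the map $R_\Phi$ of $(E_v,\Pi_v)$ has a sink of period $m$, then $f_v$ has a sink of period at least $m$.
\end{enumerate}
\end{lemma}

\begin{lemma}\label{lem:holder}
For $0<\alpha<1$ there are $\delta,A>0$ and a profile with $\|\Phi\|_{1+\alpha}\le A$ such that, for every system in $\Sigma_\alpha(\delta)$, the map $R_\Phi$ has a sink of period $5^n$ for every $n\ge0$. For each $\alpha$-little subfamily of $\Sigma_\alpha(\delta)$, there is a profile in $c^{1+\alpha}$ with the same bound which does this for all the systems of the subfamily.
\end{lemma}

\begin{lemma}\label{lem:c1}
There are $\delta,A>0$ with the following property. For each $0$-little subfamily of $\Sigma_0(\delta)$ there is a profile with $\|\Phi\|_1\le A$ such that, for every system of the subfamily, $R_\Phi$ has a sink of period $4^n$ for every $n\ge0$.
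\end{lemma}

\begin{proof}[Proof of Theorems \ref{thm:open} and \ref{thm:compact}]
Take $\delta,A$ from Lemma~\ref{lem:holder}, or from Lemma~\ref{lem:c1} in the $C^1$ case, and apply Lemma~\ref{lem:reduction}.

For Theorem~\ref{thm:open}, let $\Phi$ be the first profile of Lemma~\ref{lem:holder} and put $f=f^\Phi$. Every diffeomorphism $F$ with $\|F-f\|_{1+\alpha}<\varepsilon$ equals $f_v$ for $v=F-f$. So it has sinks of arbitrarily large periods. As $\cU$ is arbitrary, the theorem follows.

For Theorem~\ref{thm:compact}, the systems $(E_v,\Pi_v)$ with $v\in\cK$ form an $\alpha$-little family, which does not depend on $\Phi$. We take the profile associated with this family, and conclude in the same way.
\end{proof}

\subsection{The return map near the tangency}
\begin{proof}[Proof of Lemma \ref{lem:reduction}]
Let $k$ be the period of $O$. By a $C^\infty$-small perturbation near its orbit, we make its multipliers non-resonant: none is a product of two or more of them. A second $C^\infty$-small perturbation, near one point of the old homoclinic orbit, restores the tangency. Sternberg's theorem \cite{St} then gives smooth coordinates $(x,y)\in\R\times\R^{d-1}$ near $O$ in which $g^k(x,y)=(\mu x,\Lambda y)$. By $(H_1)$ we have $\|\Lambda^n\|\,|\mu|^n\to0$.

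Choose two points $z_*=(x_*,0)$ and $g^l(z_*)=(0,y_*)$ of the orbit of tangency, close to $O$, with $l>0$. Write $g^l=(G_1,G_2)$ near $z_*$. The tangency means that $\partial_xG_1(z_*)=0$. Hence there is $e\in\R^{d-1}$ with $\partial_yG_1(z_*)e=1$. Fix small neighborhoods $U$ of $z_*$ and $V$ of $(0,y_*)$ whose closures contain no other point of the closure of this orbit.

Fix $\gamma>1$ with $\alpha\gamma<1$. For $n$ large, let $y_n=O(\|\Lambda^n\|)$ solve $y_n=\Lambda^nG_2(x_*,y_n)$, and put
\[ \sigma=|\mu|^{-\gamma n},\qquad \rho=\sigma\big(\|\Lambda^n\|\,|\mu|^{-n}\big)^{1/2},\qquad \tau=\mu^{-n}x_*-G_1(x_*,y_n). \]
Let $g_n$ be $g$ followed by a diffeomorphism supported in $V$ which is the translation by $(\tau,0)$ on a fixed neighborhood of $(0,y_*)$. As $\tau\to0$, we can do this with $g_n\to g$ in $C^\infty$. Let $\omega(y)$ be a fixed bump function, equal to $1$ near $0$ and with small support. We define
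\[ f^\Phi=g_n\circ K,\qquad K(x,y)=\Big(x,\;y+\mu^{-n}\sigma\,\Phi\Big(\frac{x-x_*}{\sigma}\Big)\omega(y)\,e\Big). \]
The map $K$ is supported in $U$, and $\|K-\id\|_{1+\alpha}=O(A|\mu|^{-n}\sigma^{-\alpha})\to0$. This gives (a) for $n$ large and $\varepsilon$ small.

We use the coordinates $z=(x_*+\sigma\xi,\,y_n+\rho\eta)$, with $(\xi,\eta)\in I^d$, and treat the value of $\Phi$ as an independent variable $w\in[-2,2]$. Let $\cR_v(\xi,\eta,w)$ be the coordinates of the point obtained by applying first
\[ z\mapsto\pi\Big(g_n\big(z+(0,\mu^{-n}\sigma we)\big)+v(z)\Big) \]
and then $l+kn-1$ times the map $(g_n)_v$. For $n$ large and $v$ small, the intermediate points follow the homoclinic orbit once. They avoid $U$, and enter $V$ only at time $l$. So $\cR_v$ does not depend on $\Phi$, and $f_v^{\,l+kn}$ reads $(\xi,\eta)\mapsto\cR_v(\xi,\eta,\Phi(\xi))$ wherever $|\Phi(\xi)|\le2$.

Let $\Delta G_i=G_i(x_*+\sigma\xi,\,y_n+\rho\eta+\mu^{-n}\sigma we)-G_i(x_*,y_n)$. Then
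\[ \cR_0=\big(\mu^n\sigma^{-1}\Delta G_1,\;\rho^{-1}\Lambda^n\Delta G_2\big). \]
The numbers $|\mu|^n\sigma$, $|\mu|^n|y_n|$, $|\mu|^n\rho/\sigma$ and $\|\Lambda^n\|\sigma/\rho$ tend to $0$. So $\cR_0$ tends to $(w,0)$ in $C^2$, by Taylor's formula. For fixed $n$, the map $\cR_v$ is a composition of finitely many maps which are $C^{1+\alpha}$-close to smooth ones. Hence $\cR_v\to\cR_0$ in $C^{1+\alpha}$ as $\|v\|_{1+\alpha}\to0$.

By Lemma~\ref{lem:implicit}, for $\xi'\in I$ the equation $\cR_v(\xi,\eta,w)=(\xi',\eta')$ is equivalent to
\[ w=\xi'+W(\xi,\eta,\xi'),\qquad\eta'=Y(\xi,\eta,\xi'). \]
The maps $W$ and $Y$ are as small as we like in $C^{1+\alpha}$, if $n$ is large and then $\varepsilon$ is small. We take as memory the previous point of the orbit, scaled by $\vartheta=\min(\delta/2,1)$. For $p\in B=[-\vartheta,\vartheta]^d$, put
\[ E_v(\xi,\xi',p)=W\big(\xi,Y(p/\vartheta,\xi),\xi'\big),\qquad\Pi_v(\xi,p)=\vartheta\big(\xi,Y(p/\vartheta,\xi)\big). \]
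This system belongs to $\Sigma_\alpha(\delta)$ when $W$ and $Y$ are small enough, and (b) holds.

Finally let $T(\xi,\eta)=\cR_v(\xi,\eta,\Phi(\xi))$, and let $T_1$ be its first coordinate. Put
\[ \mathsf a(\xi,\eta)=\big(T_1(\xi,\eta),\vartheta(\xi,\eta)\big),\qquad\mathsf b(\xi,p)=\big(\xi,Y(p/\vartheta,\xi)\big). \]
Then $R_\Phi=\mathsf a\circ\mathsf b$ and $T=\mathsf b\circ\mathsf a$. So $\mathsf b$ sends a periodic orbit of $R_\Phi$ injectively onto a periodic orbit of $T$. Two matrix products $LL'$ and $L'L$ have the same non-zero eigenvalues, hence so do the derivatives along these two orbits. This proves (c).
\end{proof}

\subsection{Renormalization along a chain}\label{sec:chain}
Let $(E,\Pi)$ be a system, $\Phi$ a profile and $P\ge2$. Suppose that on an interval $I_0=[a-s,a+s]$ we have
\begin{equation}\label{eq:cell}
\Phi(a+s\xi)=c+ts\xi+\beta s\,\Psi(\xi),\qquad\xi\in I,
\end{equation}
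where $\Psi$ is a profile and $\beta\ne0$. Suppose also that $\Phi$ is equal to affine functions $\ell_k$ on intervals $I_k$ disjoint from $I_0$, for $1\le k<P$. Given $\xi\in I$ and $q$ in a box $\hB\subset B$, we put $x_P=a+s\xi$ and $p_1=q$, and consider the equations
\begin{equation}\label{eq:chain}
\ell_k(x_k)=x_{k+1}+E(x_k,x_{k+1},p_k),\qquad p_{k+1}=\Pi(x_k,p_k),\qquad1\le k<P.
\end{equation}
Assume that they have a unique solution with $x_k\in I_k$, that $x_k$ is interior to $I_k$, and that the solution $x_k(\xi,q),p_k(\xi,q)$ is $C^1$. We put
\[ \hP(\xi,q)=\Pi\big(a+s\xi,\,p_P(\xi,q)\big), \]
and assume that $\hP$ takes values in the interior of $\hB$ relative to $B$.

We now define points $z_0,\dots,z_{P-1}$ depending on $(\xi,\xi',q)$. With all the $x_k$ and $p_k$ evaluated at $(\xi',\hP(\xi,q))$ unless shown otherwise, let
\[ z_0=\big(a+s\xi,\,x_1,\,p_P(\xi,q)\big),\qquad z_k=(x_k,x_{k+1},p_k)\quad(1\le k<P). \]
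We define $\hE(\xi,\xi',q)$ by
\begin{equation}\label{eq:ren}
\beta s\,(\xi'+\hE)=x_1-c-ts\xi+E(z_0).
\end{equation}
The pair $(\hE,\hP)$ is the \emph{renormalization} of $(E,\Pi)$. It does not depend on $\Psi$. When it is a system, we denote by $\hR_\Psi$ its map for the profile $\Psi$.

\begin{lemma}\label{lem:lift}
If $\hR_\Psi$ has a sink of period $m$, then $R_\Phi$ has a sink of period $Pm$.
\end{lemma}
\begin{proof}
Put $\mathsf b(\xi,q)=(a+s\xi,p_P(\xi,q))$. By \eqref{eq:cell} and \eqref{eq:ren}, the equation $\Psi(\xi)=\xi'+\hE$ is equivalent to $\Phi(a+s\xi)=x_1+E(z_0)$. Together with \eqref{eq:chain}, this gives $R_\Phi^P\circ\mathsf b=\mathsf b\circ\hR_\Psi$, with intermediate abscissas in $I_1,\dots,I_{P-1}$.

Near the image by $\mathsf b$ of the sink, let $\mathsf a(x,p)=(\xi',\Pi(x,p))$, where $a+s\xi'$ is the abscissa of $R^P_\Phi(x,p)$. Then $\hR_\Psi=\mathsf a\circ\mathsf b$. By uniqueness in \eqref{eq:chain}, $R_\Phi^P=\mathsf b\circ\mathsf a$. We conclude as at the end of the previous proof. The period is exactly $Pm$ because the orbit visits $I_0$ exactly once every $P$ steps.
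\end{proof}

All our profiles will be equal to $0.7$ on $J_*=[0.6,0.8]$. If $\|E\|_0\le1/100$ and $\|DE\|_0,\|D\Pi\|_0\le1/10$, then $R_\Phi$ is a contraction of $J_*\times B$ into itself, so it has a fixed sink. By Lemma~\ref{lem:lift}, it therefore suffices to renormalize infinitely many times while keeping these bounds.

\section{The H\"older case}
We fix $0<\alpha<1$. We will choose an integer $K$, then a small $s>0$, then a small $\delta>0$. The letter $C$ denotes constants which are independent of $K,s,\delta$. The constants in $O_s(\cdot)$ may depend on $K$ and $s$, but not on $\delta$. The number $\beta$ is either $s^\alpha$ or $s^\alpha/2$, and we assume $\beta\le1/36$.

\subsection{The basic profile}
Put $(d_0,\dots,d_5)=(0,1,2,4,3,0)$ and
\[ w_0=1,\quad w_1=-\frac{8+7\beta}5,\quad w_2=\frac{2+8\beta}5,\quad w_3=\frac{1-6\beta}5,\quad w_4=\beta. \]
We have $1/6\le|w_k|\le2$ for $k\le3$, and $\sum_{k=1}^4|w_k/w_{k-1}|\le3$. The weights are chosen so that
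\begin{equation}\label{eq:moments}
\sum_{k=0}^4w_k=\sum_{k=0}^4w_kd_k=\sum_{k=0}^4w_kd_{k+1}=0.
\end{equation}

A \emph{cluster} with base point $a$ and label $(t,u)$ consists of the points $a_k=a+10sd_k$, of the intervals
\[ I_0=[a-s,a+s],\qquad I_k=[a_k-8\beta s,\,a_k+8\beta s]\quad(1\le k\le4), \]
and of the affine functions $\ell_k(x)=a_{k+1}+m_k(x-a_k)$ on $I_k$, whose slopes are
\[ m_0=t,\qquad m_k=\frac{w_{k-1}}{w_k}\quad(k=1,2,3),\qquad m_4=(1+u)\frac{w_3}{w_4}. \]

Divide $[-1/2,1/2]$ into $16K+1$ equal blocks, one for each $u\in\delta\Z\cap[-8K\delta,8K\delta]$. Fill the block of $u$ with clusters having this value of $u$, with base points $50s$ apart. Along the block, let $t$ increase from $-K\delta$ to $K\delta$ in equal steps. These steps are at most $CK^2s\delta$. Since $\alpha<1$, we can take $s$ so small that
\begin{equation}\label{eq:mesh}
K^2s\le s^\alpha.
\end{equation}
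All the intervals of all the clusters are disjoint. Let $\varphi_\beta$ be a smooth profile which is equal to $\ell_k$ on each interval $I_k$ of each cluster, and to $0.7$ on $J_*$.

\subsection{One step of renormalization}
Each cluster gives data as in Section~\ref{sec:chain}, with $P=5$, $c=a_1$ and $\hB=B$. We consider systems which satisfy, for some $0<\theta\le\delta$ and for $i=1,2,3$,
\begin{equation}\label{eq:hyp}
\|E\|_0\le K\delta,\qquad\|\partial_iE\|_0\le K\delta,\qquad[\partial_iE]_\alpha\le\delta,\qquad\|D\Pi\|_\alpha\le\theta.
\end{equation}
One of these quantities is not contracted, and we follow it scale by scale:
\[ N(E,h)=\sup_{0<|z-z'|\le h}\frac{|\partial_1E(z)-\partial_1E(z')|}{|z-z'|^\alpha}. \]
Note that $N(E,2)=[\partial_1E]_\alpha$.

\begin{lemma}\label{lem:step}
There are $K,s,\delta$ such that, for both values of $\beta$, the following holds. For every system satisfying \eqref{eq:hyp} there is a cluster along which the renormalization is defined and satisfies
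\begin{equation}\label{eq:neutral}
N(\hE,h)\le\frac{s^\alpha}\beta N(E,sh)+\frac\theta{16}\qquad\text{for all }h>0.
\end{equation}
Moreover $(\hE,\hP)$ satisfies \eqref{eq:hyp} with $\theta/2$ in place of $\theta$, except possibly for the bound on $[\partial_1\hE]_\alpha$.
\end{lemma}

\begin{proof}
\emph{The chain.} Consider any cluster. When $E=0$, the solution of \eqref{eq:chain} is
\begin{equation}\label{eq:model}
x_k=a_k+\frac{\beta s\,\xi}{(1+u)w_{k-1}},\qquad1\le k\le4,
\end{equation}
and $|x_k-a_k|\le7\beta s$. In general we express the $p_k$ in terms of $q$ and the $x_k$, and apply Lemma~\ref{lem:implicit}. For $\delta$ small, there is a unique solution in the intervals $I_k$. It is interior, and it is $O_s(\delta)$-close to \eqref{eq:model} in $C^{1+\alpha}$.

As $p_{k+1}=\Pi(x_k,p_k)$, we have $\|Dp_k\|_\alpha=O_s(\theta)$ for $k\ge2$. Hence
\[ \|D\hP\|_\alpha\le s\theta+O_s(\theta^2)\le\theta/2. \]
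We record three consequences for the points $z_0,\dots,z_4$.
\begin{enumerate}[(i)]
\item Each $z_k$ is an $s$-Lipschitz function of $(\xi,\xi',q)$. Indeed the coordinates $a+s\xi$ and $x_5=a+s\xi'$ are $s$-Lipschitz, and all the others have Lipschitz constant at most $7\beta s+O_s(\delta)\le s$.
\item Apart from the coordinate $a+s\xi$ of $z_0$, the derivatives of the $z_k$ with respect to $(\xi,q)$ are $O_s(\theta)$ in $C^\alpha$.
\item Fix a value $\bar p$ of $\Pi$, and put $\bar z(a)=(a,a,\bar p)$. The last coordinate of $z_k$ is a value of $\Pi$, so it is within $2\theta$ of $\bar p$. In particular $|z_k-\bar z(a)|\le Cs$.
\end{enumerate}

\emph{A formula for $\hE$.} Put $\tilde w_0=1$ and $\tilde w_k=1/(m_1\cdots m_k)$. Thus $\tilde w_k=w_k$ for $k\le3$, and $\tilde w_4=\beta/(1+u)$. The equations \eqref{eq:chain} read $m_k(x_k-a_k)=x_{k+1}-a_{k+1}+E(z_k)$. Multiplying them by $\tilde w_k$ and adding, we get
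\[ x_1-a_1=\tilde w_4s\xi'+\sum_{k=1}^4\tilde w_kE(z_k). \]
So \eqref{eq:ren} becomes
\begin{equation}\label{eq:formula}
\hE=-\frac{u}{1+u}\,\xi'-\frac t\beta\,\xi+\frac1{\beta s}\sum_{k=0}^4\tilde w_kE(z_k).
\end{equation}
We differentiate this, using (ii), \eqref{eq:model} and $u=O_s(\delta)$. With remainders measured in the $C^\alpha$ norm, we obtain
\begin{align}
\partial_1\hE&=\frac{\partial_1E(z_0)-t}\beta+O_s(\delta\theta),\label{eq:d1}\\
\partial_2\hE&=-u+\sum_{k=0}^4\partial_2E(z_k)+\sum_{k=1}^4\frac{w_k}{w_{k-1}}\,\partial_1E(z_k)+O_s(\delta^2),\label{eq:d2}\\
\partial_3\hE&=O_s(\delta\theta).\label{eq:d3}
\end{align}

\emph{The seminorms.} By (i), formula \eqref{eq:d1} gives \eqref{eq:neutral} as soon as $O_s(\delta)\le1/16$. Likewise $[\partial_2\hE]_\alpha\le8s^\alpha\delta+O_s(\delta^2)$ and $[\partial_3\hE]_\alpha=O_s(\delta^2)$. Both are at most $\delta$.

\emph{The value.} Take $\xi=\xi'=0$. Then $z_k=(a_k,a_{k+1},\bar p)+O_s(\delta)$ and $\tilde w_k=w_k+O_s(\delta)$. Hence
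\[ \sum_k\tilde w_kE(z_k)=\sum_kw_kE(a_k,a_{k+1},\bar p)+O_s(\delta^2). \]
By \eqref{eq:moments}, the last sum vanishes when $E$ is affine. Within distance $Cs$ of $\bar z(a)$, the function $E$ differs from its tangent affine function by at most $C\delta s^{1+\alpha}$. As $\beta\ge s^\alpha/2$, formula \eqref{eq:formula} gives
\begin{equation}\label{eq:value}
|\hE(0,0,q)|\le C\delta+O_s(\delta^2).
\end{equation}

\emph{Choice of the cluster.} The two sums in \eqref{eq:d2} have a total of absolute value at most $8K\delta$. When the points $z_k$ move in the whole domain, this total varies by at most $C\delta$. So there is a value of $u$ such that, for every cluster in its block,
\[ \|\partial_2\hE\|_0\le C\delta+O_s(\delta^2). \]
In this block, consider the number $t-\partial_1E(\bar z(a))$. It is non-positive for the first cluster and non-negative for the last one. From one cluster to the next it changes by at most $CK^2s\delta+(50s)^\alpha\delta$, which is at most $Cs^\alpha\delta$ by \eqref{eq:mesh}. So for some cluster its absolute value is at most $Cs^\alpha\delta$. For this cluster, (iii) and \eqref{eq:d1} give
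\[ \|\partial_1\hE\|_0\le C\delta+O_s(\delta^2). \]
With \eqref{eq:d3} and \eqref{eq:value}, we conclude that $\|\hE\|_0$ and the $\|\partial_i\hE\|_0$ are at most $C_0\delta+O_s(\delta^2)$, where $C_0$ is independent of $K,s,\delta$. We choose $K\ge C_0+1$, then $s$, then $\delta$.
\end{proof}

\subsection{Iteration}
\begin{proof}[Proof of Lemma \ref{lem:holder}]
Take $K,s,\delta$ from Lemma~\ref{lem:step}, with $K\delta\le1/100$. Given a sequence $\beta_n\in\{s^\alpha,s^\alpha/2\}$, we define profiles $\Phi_n$ by
\begin{equation}\label{eq:selfsimilar}
\Phi_n(x)=\varphi_{\beta_n}(x)+\beta_ns\sum_a\Phi_{n+1}\Big(\frac{x-a}s\Big),
\end{equation}
where $a$ runs over the base points of all the clusters.

To see that this makes sense, expand \eqref{eq:selfsimilar} as $\Phi_0=\sum_n\psi_n$. Here $\psi_n$ is a sum of rescaled copies of $\varphi_{\beta_n}$ with disjoint supports. Let $j(n)$ be the number of indices $m<n$ with $\beta_m=s^\alpha/2$. For a constant $A_0$ depending only on the two functions $\varphi_\beta$, we have
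\[ \|\psi_n^{(i)}\|_0\le A_0\,2^{-j(n)}s^{n(1+\alpha-i)},\qquad i=0,1,2. \]
By Lemma~\ref{lem:lacunary}, $\|\Phi_0\|_{1+\alpha}\le A$ with $A$ independent of the sequence, and the same holds for each $\Phi_n$. The tail $\sum_{m\ge n}\psi_m$ has norm at most $2^{-j(n)}A$. So $\Phi_0\in c^{1+\alpha}$ if $j(n)\to\infty$.

On every cluster, $\Phi_n$ has the form required in Section~\ref{sec:chain}, with $\Psi=\Phi_{n+1}$. It also equals $0.7$ on $J_*$. Start from a system $(E_0,\Pi_0)\in\Sigma_\alpha(\delta)$, and let $(E_{n+1},\Pi_{n+1})$ be the renormalization of $(E_n,\Pi_n)$ given by Lemma~\ref{lem:step}, with $\beta=\beta_n$ and $\theta=2^{-n}\delta$. This can be continued as long as $N(E_n,2)\le\delta$. The $n$th system then has a fixed sink for the profile $\Phi_n$. By Lemma~\ref{lem:lift}, it gives a sink of period $5^n$ of $R_{\Phi_0}$.

If $\beta_i=s^\alpha$ for $m\le i<n$, then \eqref{eq:neutral} gives
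\begin{equation}\label{eq:iterate}
N(E_n,2)\le N(E_m,2s^{n-m})+\delta/8.
\end{equation}
Take first $\beta_n=s^\alpha$ for all $n$. Since $N(E_0,2)\le\delta/2$, we get $N(E_n,2)\le\delta$ for all $n$. This proves the first statement.

Now consider an $\alpha$-little family of initial systems. Suppose that $\beta_0,\dots,\beta_{m-1}$ are chosen, and that $N(E_m,2)\le\delta/2$ for the whole family. The $m$th renormalizations form again an $\alpha$-little family, so $N(E_m,h)\to0$ uniformly as $h\to0$. We continue with $\beta_i=s^\alpha$. By \eqref{eq:iterate}, the renormalizations stay defined, and there is $n$ such that $N(E_n,2)\le\delta/5$ for the whole family. We then take $\beta_n=s^\alpha/2$. By \eqref{eq:neutral},
\[ N(E_{n+1},2)\le2\delta/5+\delta/16\le\delta/2, \]
and we can start again with $m=n+1$. In this way $j(n)\to\infty$, which proves the second statement.
\end{proof}

\begin{remark}
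Taking $E=-v(x)$ and $\Pi$ constant, we obtain a $C^{1+\alpha}$-open set of interval maps $\Phi+v$ with infinitely many attracting cycles. This is in contrast with integer regularity, where hyperbolic interval maps are dense \cite{KSS}. The assumption $\alpha<1$ is essential in \eqref{eq:mesh}: there are about $1/s$ clusters, and the slope must be compensated with precision $s^\alpha$.
\end{remark}

\section{The $C^1$ case}
The derivative of a perturbation may now have an arbitrarily poor modulus of continuity. So we must be able to pass to an arbitrarily small scale in one step. For this we work near a cycle with multiplier close to $-1$. The position of this cycle depends on the perturbation, so we place candidate intervals all along the region where it may lie. In this section the constants in $O(\cdot)$ are independent of $\delta$ and of the scale $\sigma$.

Let $\varphi$ be a smooth profile which equals $0.7$ on $J_*$ and satisfies
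\[ \varphi(x)=-\tfrac12\big(x+\tfrac12\big)\ \text{ on }[-0.7,-0.3],\qquad\varphi(x)=2x-\tfrac12\ \text{ on }[-0.2,0.2]. \]
A \emph{label} is a pair $(t,u)\in(\frac\delta4\Z)^2$ with $|t|\le\delta$ and $|u|\le7\delta$. The number $n_0$ of labels does not depend on $\delta$. We put $\beta=-(1+u)/2$, so that $|\beta|\le0.6$ for $\delta$ small.

Given a small $\sigma>0$, a \emph{center} is a point of $[-0.6,-0.4]$ which belongs to one of the triples $\sigma(100i+\{0,10,30\})$, $i\in\Z$. We give the same label to the centers of a triple, and let the labels run through all their values periodically in $i$. Let $\chi$ be a smooth function supported in $(-2,2)$, with $\chi(\xi)=\xi$ on $I$. For a profile $\Psi$, we put
\begin{equation}\label{eq:c1profile}
\Phi(x)=\varphi(x)+\sigma\sum_a\Big[\big(t+\tfrac12\big)\chi+\beta\Psi\Big]\Big(\frac{x-a}\sigma\Big),
\end{equation}
where $a$ runs over the centers and $(t,u)$ is the label of $a$. Around each center, \eqref{eq:cell} holds with $s=\sigma$ and $c=\varphi(a)$. At distance at least $2\sigma$ from all the centers, $\Phi=\varphi$.

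\begin{lemma}\label{lem:c1step}
There is $\delta>0$ with the following property. Consider a $0$-little family of systems such that
\begin{equation}\label{eq:c1hyp}
\|E\|_0\le1/100,\qquad\|\partial_iE\|_0\le\delta\quad(i=1,2,3),\qquad\|D\Pi\|_0\le\delta.
\end{equation}
If $\sigma$ is small enough, each of them has a renormalization with $P=4$ around some center. After an affine change of the memory variable, these renormalizations satisfy \eqref{eq:c1hyp} and form a $0$-little family.
\end{lemma}

\begin{proof}
\emph{The cycle.} The map $\varphi$ has the cycle $\{-1/2,0\}$, with multiplier $-1$. By the contraction principle, $R_\varphi$ has a cycle $(\bar x_1,\bar p_1),(\bar x_2,\bar p_2)$ with $\bar x_1$ within $1/50$ of $-1/2$ and $\bar x_2$ within $1/50$ of $0$. Put $\bar z_1=(\bar x_1,\bar x_2,\bar p_1)$ and $\bar z_2=(\bar x_2,\bar x_1,\bar p_2)$. Let
\[ \Gamma=2\partial_2E(\bar z_1)+2\partial_2E(\bar z_2)-2\partial_1E(\bar z_1)+\partial_1E(\bar z_2), \]
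so that $|\Gamma|\le7\delta$. Choose a label with $|t-\partial_1E(\bar z_1)|\le\delta/8$ and $|u-\Gamma|\le\delta/8$.

\emph{The center.} With $L=100(n_0+1)$, there is a whole triple with this label within distance $L\sigma$ of $\bar x_1$. We claim that for one of its points $a$, the mirror image $a^*=2\bar x_1-a$ is at distance at least $4\sigma$ from all the centers. Otherwise the three mirror images would be at distance less than $4\sigma$ from the three points of a single triple, in increasing order. But their successive gaps are $20\sigma,10\sigma$, while those of a triple are $10\sigma,20\sigma$. This is impossible.

\emph{The chain.} We take
\[ I_1=I_3=[\bar x_2-L\sigma,\bar x_2+L\sigma],\qquad I_2=[a^*-2\sigma,a^*+2\sigma]. \]
On these intervals $\Phi=\varphi$, with slopes $m_1=m_3=2$ and $m_2=-1/2$. Let $\hB$ be the set of $q\in B$ with $|q-\bar p_2|\le2\sigma$. We use $(q-\bar p_2)/(2\sigma)$ as the new memory variable, for both $q$ and $\hP$.

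Subtract the equations of the cycle from \eqref{eq:chain}, and measure all the deviations from the cycle in units of $\sigma$. We get an $O(\delta)$-perturbation, in $C^1$ on a bounded box, of the linear equations whose solution is
\[ x_3-\bar x_2=\tfrac12(x_4-\bar x_1),\qquad x_2-\bar x_1=-(x_4-\bar x_1),\qquad x_1-\bar x_2=-\tfrac12(x_4-\bar x_1). \]
Here $x_4=a+\sigma\xi$. By Lemma~\ref{lem:implicit}, the chain has a unique solution. It is interior, and $O(\delta\sigma)$-close to the linear one in $C^1$. In the new memory variable, $\|\hP\|_0=O(\delta)$ and $\|D\hP\|_0\le\delta/2+O(\delta^2)\le\delta$. So the renormalization is defined.

\emph{The estimates.} We have $\varphi(a)=\bar x_2+E(\bar z_1)-\frac12(a-\bar x_1)$. So the right-hand side of \eqref{eq:ren} is $-\frac12\sigma\xi'+O(\delta\sigma)$, and $\|\hE\|_0=O(\delta)\le1/100$.

Next we differentiate \eqref{eq:chain} and \eqref{eq:ren}. Every term which involves the memory is $O(\delta^2)$ in units of $\sigma$. We get $\partial_3\hE=O(\delta^2)$ and
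\begin{align*}
\partial_1\hE&=\frac{\partial_1E(z_0)-t}\beta+O(\delta^2),\\
\partial_2\hE&=-u+\sum_{k=0}^3\partial_2E(z_k)+\sum_{k=1}^3\frac{\partial_1E(z_k)}{m_k}+O(\delta^2).
\end{align*}
The point $z_k$ is within $O(\sigma)$ of $\bar z_1$ for $k$ even, and of $\bar z_2$ for $k$ odd. The derivatives $DE$ are equicontinuous. So as $\sigma\to0$, uniformly on the family, $\partial_1E(z_0)-\partial_1E(\bar z_1)$ tends to $0$, and the total of the two sums differs from $\Gamma$ by a quantity which tends to $0$. By the choice of the label, $\|\partial_i\hE\|_0\le\delta$ when $\delta$ is small and then $\sigma$ is small. For this fixed $\sigma$, the new family is $0$-little.
\end{proof}

\begin{proof}[Proof of Lemma \ref{lem:c1}]
Take $\delta\le1/100$ as in Lemma~\ref{lem:c1step}. Systems in $\Sigma_0(\delta)$ satisfy \eqref{eq:c1hyp}. Applying the lemma repeatedly, we obtain scales $\sigma_0,\sigma_1,\dots$ and renormalizations of all orders for the whole family. This is possible because renormalizations do not depend on $\Psi$.

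Define $\Phi_n$ by \eqref{eq:c1profile}, with $\sigma=\sigma_n$ and $\Psi=\Phi_{n+1}$. In the expansion of $\Phi_0$, the terms of depth $n$ have $C^1$ norm $O(0.6^n)$. So $\Phi_0$ is a profile whose norm is bounded by a constant $A$ independent of the scales, and the same holds for each $\Phi_n$. The $n$th renormalization has a fixed sink in $J_*$ for the profile $\Phi_n$. By Lemma~\ref{lem:lift}, it gives a sink of period $4^n$ of $R_{\Phi_0}$.
\end{proof}

\appendix
\section{Two estimates in H\"older spaces}
\begin{lemma}\label{lem:implicit}
Let $0\le\alpha<1$ and let $\Omega,Z$ be boxes. Let $L$ be an invertible matrix and $b$ an affine map such that $L^{-1}b(Z)$ lies in the interior of $\Omega$. If $H$ is defined on $\Omega\times Z$ and $\|H\|_{1+\alpha}$ is small enough, then
\[ Lx=b(z)+H(x,z) \]
has a unique solution $x(z)\in\Omega$. It is interior, and $\|x-L^{-1}b\|_{1+\alpha}\le C\|H\|_{1+\alpha}$. The constants depend only on $\|L^{-1}\|$, $\|Db\|$ and the distance from $L^{-1}b(Z)$ to $\partial\Omega$. If $H$ ranges in an $\alpha$-little family, then so does $x$.
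\end{lemma}
\begin{proof}
The map $x\mapsto L^{-1}(b(z)+H(x,z))$ is a contraction of $\Omega$ into its interior. Its fixed point is $C^1$ by the implicit function theorem, and
\[ Dx=(L-\partial_xH)^{-1}(Db+\partial_zH), \]
where the derivatives of $H$ are taken at $(x(z),z)$. Thus $x$ is uniformly Lipschitz. The bound and the last statement follow from this formula.
\end{proof}

\begin{lemma}\label{lem:lacunary}
Let $0<\alpha,s<1$. Let $\psi_n$, $n\ge0$, be smooth functions on $I$ with $\|\psi_n^{(i)}\|_0\le A_0s^{n(1+\alpha-i)}$ for $i=0,1,2$. Then $\|\sum_n\psi_n\|_{1+\alpha}\le CA_0$, where $C$ depends only on $s$ and $\alpha$.
\end{lemma}
\begin{proof}
The series converges in $C^1$. For two points at distance $h$, the derivative of the sum varies by at most
\[ A_0\sum_{s^n\ge h}h\,s^{-n(1-\alpha)}+2A_0\sum_{s^n<h}s^{n\alpha}\le CA_0h^\alpha.\qedhere \]
\end{proof}

\end{document}
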